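# Cayley–Hamilton in LAP and the universality of the skew Oddtown theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cayley–Hamilton theorem, the multiplicativity of the determinant and $AB=I\to BA=I$ in the theory LAP, and hence in the logspace counting theories $V{\oplus}L$ and $V\#L$. This answers questions of Soltys and Cook (2004) and of Cook and Fontes (2012). We then prove a converse over $\mathbb F_2$: over $V^0(2)$, the skew Oddtown theorem axiomatizes all $\forall\Sigma^B_0$ theorems of $V{\oplus}L$. In propositional terms, every refutation in Frege or in Perron's logspace system $GL^*$ can be converted in polynomial time into a single affine substitution instance of skew Oddtown.

## 1. Introduction

Perron [P] constructed a proof system $GL^*$ that captures reasoning in the logspace theory $VL$. His work belongs to Cook's program [CN], which studies the theories
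$$V^0(2)\subseteq VTC^0\subseteq VNC^1\subseteq VL\subseteq V{\oplus}L\subseteq V\#L\subseteq VNC\subseteq VP$$
and their proof systems. The first four correspond to $AC^0[2]$-Frege, $TC^0$-Frege, Frege and $GL^*$. The program seeks the weakest theory that proves a given theorem, and natural tautologies that could separate the proof systems. Linear algebra has been a main test case for both aims [BBP, SC].

### Previous results

*Upper bounds.* Soltys and Cook [SC] introduced LAP, a theory of matrices with powering and quantifier-free induction. They proved Cayley–Hamilton in a stronger, polynomial-time theory. They asked whether LAP proves it, or even proves $AB=I\to BA=I$. Cook and Fontes [CF] interpreted LAP in $V{\oplus}L$ and $V\#L$, the theories matching the complexity of the determinant over $\mathbb F_2$ and $\mathbb Z$, and left the same questions open there.

The best known bounds use $NC^2$ reasoning. Hrubeš and Tzameret [HT] gave quasipolynomial Frege proofs, and Tzameret and Cook [TC] gave proofs in $VNC^2$. Ken and Kuroda [KK] extended the latter to matrix rank. See [GGRT] for a 2026 account.

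*Reversals.* The matrix identities imply the pigeonhole principle [SU]. The Oddtown theorem implies both the pigeonhole principle and counting modulo 2 [Ke]. These consequences are already provable in $VTC^0$. Complete families of tautologies for strong systems are known [Bu, A1], but they were designed to encode proofs or computations.

### New results

Let $\mathrm{LAP}_-$ be LAP without multiplicative inverses, so that its scalars form an arbitrary commutative ring.

**Theorem 1.** *$\mathrm{LAP}_-$ proves the Cayley–Hamilton theorem, $\det(AB)=\det A\det B$, and $AB=I\to BA=I$ for square matrices. Hence $V{\oplus}L$ proves them over $\mathbb F_2$, and $V\#L$ proves them over $\mathbb Z$.*

By the reductions in [SC] and [KK], LAP therefore also proves the cofactor expansion, the axiomatic definition of the determinant, and the correctness of Mulmuley's rank algorithm.

The *skew Oddtown theorem* SO (see [BF]) says that there are no sets $A_1,\dots,A_m,B_1,\dots,B_m\subseteq[m-1]$ with $|A_i\cap B_i|$ odd for all $i$ and $|A_i\cap B_j|$ even for all $i<j$. Equivalently, over $\mathbb F_2$, an $m\times(m-1)$ matrix times an $(m-1)\times m$ matrix is never lower unitriangular. Let $O_m$ be the CNF describing a counterexample, with extra variables for the partial sums of the inner products. We write SO as a $\forall\Sigma^B_0$ sentence in the same way.

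**Theorem 2.** *$V{\oplus}L$ and $V^0(2)+\mathrm{SO}$ prove the same $\forall\Sigma^B_0$ sentences.*

For example, $V^0(2)+\mathrm{SO}$ proves the counting principle for every modulus, and the consistency of Frege and of $GL^*$.

For the propositional form of this result we need a definition.

**Definition.** Let $Q$ be a set of polynomials of degree at most 2 over $\mathbb F_2$. A *certificate of order $m$* for $Q$ is a pair of matrices $A,B$ of affine forms, of sizes $m\times(m-1)$ and $(m-1)\times m$, such that

- every diagonal entry of $AB$ is $1$, and
- every entry of $AB$ above the diagonal belongs to $Q\cup\{0\}$.

A common zero of $Q$ would turn a certificate into a counterexample to SO. For example, a certificate for $\{x,1+x\}$ is
$$\begin{pmatrix}x&1+x\\1&0\\0&1\end{pmatrix}\begin{pmatrix}1&1&0\\1&0&1\end{pmatrix}=\begin{pmatrix}1&x&1+x\\1&1&0\\1&0&1\end{pmatrix}.$$

For a CNF $F$, take a new variable $w_{C,l}$ for each clause $C$ and literal $l$, and read $\neg x$ as $1+x$. Let $Q_F$ consist of $1+\sum_{l\in C}w_{C,l}\,l$ for each clause $C$, and $z^2+z$ for each variable $z$. A certificate for $F$ is a certificate for $Q_F$. Call a refutation system for CNFs *$V{\oplus}L$-sound* if $V{\oplus}L$ proves its soundness.

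**Theorem 3.** *Certificates form a $V{\oplus}L$-sound refutation system. Conversely, refutations in any $V{\oplus}L$-sound system can be converted into certificates in polynomial time. This applies in particular to Frege and to $GL^*$.*

This is an analogue for proofs of Valiant's theorem that every small formula is a projection of a small determinant [V].

**Corollary 4.**

(a) *Let $\mathcal R$ be Frege, $TC^0$-Frege or $AC^0[2]$-Frege. The formulas $O_m$ have polynomial-size $\mathcal R$-refutations if and only if $\mathcal R$ simulates every $V{\oplus}L$-sound system. So if any CNFs with short $GL^*$ refutations are hard for Frege, then skew Oddtown is hard for Frege.*

(b) *Let $s$ be the least size of a Frege refutation of $F$, and $m$ the least order of a certificate for $F$. Then $m\le(s+|F|)^{O(1)}$ and $s\le 2^{O(\log^2(m+|F|))}$.*

Li, Tzameret and Wang [LTW] characterized Frege up to quasipolynomial size by noncommutative formulas. Part (b) does so with one product of two affine matrices.

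### Sources of the ideas

Section 2 combines the classical cyclic-vector proof of Cayley–Hamilton with Strassen's method of perturbing and extracting a coefficient [St], also used in [Ka, HT]. Section 4 uses the syzygies behind Buchberger's criterion. Its final factorization was suggested by Malcolmson's description of universal localization [M]. Section 5 follows the pattern of Boolean-valued model constructions for extended Frege (see [Kr]).

## 2. Proof of Theorem 1

### 2.1 The theory

We treat LAP as a first-order theory, as in [KK]. It has sorts for indices, scalars and matrices. Terms are built from index arithmetic, case distinctions on indices, ring operations, matrix entries, the sum of all entries of a matrix, powers $A^k$, and matrices whose $(i,j)$ entry is a given term.

Induction is allowed for open formulas. A statement such as "$f(i,j)=0$ for all $i,j\le n$" is a matrix equation, so it is open. The rules for rearranging finite sums and for block multiplication are provable [SC]. We argue in a model $K$ of $\mathrm{LAP}_-$.

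The first lemma is a truncated form of an interpretation in [KK].

**Lemma 5.** *For every index $N\ge2$, the structure $K[t]/(t^N)$, with the same indices, is a model of $\mathrm{LAP}_-$. The coefficients of its terms are given by terms over $K$.*

*Proof.* Represent $X=\sum_{j<N}X^{(j)}t^j$ by stacking its coefficient matrices. Entries, sums and case distinctions act coefficientwise, and products are convolutions. The ring axioms follow by rearranging sums.

Let $\tau(X)$ be the block lower triangular matrix with $(i,j)$ block $X^{(i-j)}$. Then $\tau(XY)=\tau(X)\tau(Y)$. Define $X^k$ as the first block column of $\tau(X)^k$. Open induction gives $\tau(X^k)=\tau(X)^k$, and the powering axioms follow.

By induction on terms, the coefficients of each term are given by a term over $K$. So matrices defined by terms exist, and open formulas translate into open formulas. This gives open induction. ∎

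If $X\equiv I\pmod t$, then $(I-X)^N=0$. So $X$ has a two-sided inverse, given by the term $\sum_{j<N}(I-X)^j$.

For an $n\times n$ matrix $A$, let $A_k$ be its bottom right $k\times k$ submatrix, and write
$$A_k=\begin{pmatrix}a&r\\ s&M\end{pmatrix},\qquad M=A_{k-1}.$$
LAP defines the characteristic polynomial $\chi_k(x)=\sum_{i=0}^kp_{k,i}x^{k-i}$ of $A_k$ by Berkowitz's algorithm [SC]. That is, $p_{k,i}=p_{k,i}(A)$ is a term satisfying $p_{0,0}=1$ and
$$p_{k,i}=p_{k-1,i}-a\,p_{k-1,i-1}-\sum_{j=0}^{i-2}(rM^js)\,p_{k-1,i-2-j}\qquad(0\le i\le k).\tag{1}$$
Coefficients out of range and products with empty blocks are zero. By definition,
$$\det A=(-1)^np_{n,n},\qquad \operatorname{adj}A=(-1)^{n-1}\sum_{i<n}p_{n,i}A^{n-1-i}.$$
The Cayley–Hamilton theorem is the equation $\chi_n(A)=0$.

**Lemma 6.** *Let $N>\delta n$. Let $X$ be an $n\times n$ matrix over $K[t]/(t^N)$ of degree at most $\delta$, with coefficient $A$ at $t^\delta$. For $i,k\le n$, both $X_k^i$ and $p_{k,i}(X)$ have degree at most $\delta i$. Their coefficients at $t^{\delta i}$ are $A_k^i$ and $p_{k,i}(A)$.*

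*Proof.* For the powers, use induction on $i$. For $p_{k,i}$, use induction on $k$, simultaneously for all $i$. If matrix entries have weight 1 and $p_{k-1,j}$ has weight $j$, then every summand in (1) has weight $i$. Both induction statements are matrix equations over $K$. ∎

### 2.2 Cayley–Hamilton

Write $e_1,e_2,\dots$ for the unit column vectors.

**Lemma 7.** *If $\chi_{k-1}(A_{k-1})=0$, then $\chi_k(A_k)e_1=0$.*

*Proof.* Write $\chi_{k-1}=\sum_jc_jx^j$ and put $H(x)=\sum_jc_j\sum_{i<j}x^iM^{j-1-i}$. By telescoping,
$$(xI-M)H(x)=\chi_{k-1}(x)I-\chi_{k-1}(M)=\chi_{k-1}(x)I.$$
Equation (1) says that $\chi_k(x)=(x-a)\chi_{k-1}(x)-rH(x)s$. Therefore
$$(xI-A_k)\,v(x)=\chi_k(x)e_1,\qquad\text{where } v(x)=\begin{pmatrix}\chi_{k-1}(x)\\H(x)s\end{pmatrix}=\sum_{j<k}v_jx^j.$$
Compare coefficients of $x^j$, multiply by $A_k^j$, and sum. With $v_{-1}=v_k=0$, this gives
$$\chi_k(A_k)e_1=\sum_{j=0}^kA_k^j(v_{j-1}-A_kv_j)=0.\qquad∎$$

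One could obtain the other columns by permuting $A$, but that requires an induction hypothesis quantified over matrices. Instead we deform $A$ so that the first column determines all the others.

Let $J$ be the $n\times n$ shift matrix, with $Je_i=e_{i+1}$ and $Je_n=0$. Over $K[t]/(t^{n+1})$, put
$$X=J+tA,\qquad E_k=\sum_{i\le k}p_{k,i}(X)\,X_k^{k-i}.$$
We prove the equation $E_k=0$ by open induction on $k$. The case $k=1$ is immediate.

If $E_{k-1}=0$, then $E_ke_1=0$ by Lemmas 5 and 7. Since $E_k$ commutes with $X_k$, we get
$$E_kW=0,\qquad\text{where } W=(e_1,\ X_ke_1,\ \dots,\ X_k^{k-1}e_1).$$
Modulo $t$, the matrix $X_k$ is the $k\times k$ shift, so $W\equiv I$. Hence $W$ is invertible and $E_k=0$.

By Lemma 6, the coefficient of $t^n$ in $E_n$ is $\sum_ip_{n,i}(A)A^{n-i}$. This matrix is therefore zero, which proves Cayley–Hamilton.

In particular, $M\operatorname{adj}M=(\operatorname{adj}M)M=(\det M)I$ for every square $M$. The case $i=k$ of (1) reads
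$$\det A_k=a\det M-r(\operatorname{adj}M)s.\tag{2}$$
Thus, whenever $M$ is invertible,
$$\det A_k=\det M\cdot(a-rM^{-1}s).\tag{3}$$
By (2) and induction, lower unitriangular matrices have determinant 1. By Lemma 5, all these facts also hold over $K[t]/(t^N)$.

### 2.3 Multiplicativity

Work over $K[t]/(t^{2n+1})$.

**Lemma 8.** *Let $X\equiv I\pmod t$, let $u\equiv0\pmod t$ be a column, and let $v$ be a row. Then $\det(X+uv)=\det X\cdot(1+vX^{-1}u)$.*

*Proof.* We use induction on $k$ to prove this equation for $X_k$ and the last $k$ coordinates $u_k,v_k$ of the fixed vectors $u,v$. The case $k=1$ is immediate. Write
$$X_k=\begin{pmatrix}a&r\\s&M\end{pmatrix},\qquad u_k=\begin{pmatrix}\alpha\\u'\end{pmatrix},\qquad v_k=(\beta,\ v'),$$
and put
$$\pi=a-rM^{-1}s,\quad \omega=1+v'M^{-1}u',\quad \gamma=\alpha-rM^{-1}u',\quad \eta=\beta-v'M^{-1}s.$$
Both $\pi$ and $\omega$ are $1$ modulo $t$, so they are invertible. Multiplying out verifies that
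$$X_k^{-1}u_k=\begin{pmatrix}\gamma/\pi\\M^{-1}(u'-s\gamma/\pi)\end{pmatrix},\qquad \xi:=(M+u'v')^{-1}(s+u'\beta)=M^{-1}(s+u'\eta/\omega).$$
It follows that
$$1+v_kX_k^{-1}u_k=\omega+\gamma\eta/\pi,\qquad a+\alpha\beta-(r+\alpha v')\xi=\pi+\gamma\eta/\omega.$$
The induction hypothesis is $\det(M+u'v')=\omega\det M$. Applying (3) twice gives
$$\det(X_k+u_kv_k)=\det M\cdot(\omega\pi+\gamma\eta)=\det X_k\cdot(\omega+\gamma\eta/\pi).\qquad∎$$

Now let $X=I+tA$ and $Y=I+tB$. Let $Y[j]$ agree with $Y$ in its first $j$ columns and with $I$ elsewhere. Then $Y[j]=Y[j-1]+ue_j^T$ with $u=tBe_j$, and $XY[j]=XY[j-1]+(Xu)e_j^T$.

By Lemma 8, passing from $j-1$ to $j$ multiplies both $\det Y[j]$ and $\det(XY[j])$ by $1+e_j^TY[j-1]^{-1}u$. Open induction on $j$ gives $\det(XY)=\det X\det Y$. Taking the coefficient of $t^{2n}$ and using Lemma 6, we obtain
$$\det(AB)=\det A\det B.$$

If $AB=I$, then $\det A\det B=1$. So $(\det B)\operatorname{adj}A$ is a two-sided inverse of $A$. It must equal $B$, whence $BA=I$.

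The interpretations of [CF] carry these theorems to $V{\oplus}L$ over $\mathbb F_2$ and to $V\#L$ over $\mathbb Z$. This proves Theorem 1. ∎

**Corollary 9.** *$V{\oplus}L$ proves SO.*

*Proof.* Given a counterexample $A,B$, add a zero first column to $A$ and a zero first row to $B$. The product is unchanged and has determinant 1. But now $\det B=0$ by (2), contradicting multiplicativity. ∎

## 3. Two-sorted arithmetic

The theories of [CN] have sorts for numbers and for strings, which are bounded sets of numbers. A $\Sigma^B_0$ formula has only bounded number quantifiers. We use the following facts.

1. $V^0$ consists of basic axioms and $\Sigma^B_0$ comprehension. The basic axioms for strings are extensionality and the statement that $|X|$ is one more than the largest element of $X$, or $0$ if $X$ is empty. $V^0(2)$ adds the existence of the prefix parities of a string [CN]. $V{\oplus}L$ further adds the existence of the sequence $I,A,\dots,A^k$ for square matrices over $\mathbb F_2$ [CF].

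2. $V^0(2)$ has a universally axiomatized conservative extension $\overline{V^0(2)}$ whose function symbols denote $AC^0[2]$ functions. In it, $\Sigma^B_0$ formulas of the extended language are equivalent to open formulas, and they satisfy comprehension and induction [CN, Ch. IX].

3. $VNC^1$ proves the soundness of Frege [CN, Ch. X], and $VL$ proves the soundness of $GL^*$ for $\Sigma_1^q$ formulas [P, §6]. Both theories are contained in $V{\oplus}L$ [CF].

By fact 2, $V^0(2)$ handles sums over $\mathbb F_2$. Induction gives linearity, telescoping and the interchange of double sums. For each fixed $d$, it therefore handles polynomials of degree at most $d$, coded by their coefficient arrays, and sums of coded sequences of such polynomials.

A *refutation system* is a polynomial-time relation "$\pi$ refutes $F$", not necessarily complete. We write it as $\exists W\,\mathrm{Ref}(F,\pi,W)$, where Ref is $\Sigma^B_0$ and $W$ is the polynomial-time computable record of the verification. The system is *$V{\oplus}L$-sound* if $V{\oplus}L$ proves that $\mathrm{Ref}(F,\pi,W)$ implies that $F$ is unsatisfiable. Frege and $GL^*$ refute $F$ by proving $\neg F$, and they are $V{\oplus}L$-sound by fact 3.

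The next lemma is a standard argument going back to Zambella [Z]. Here $Z^{[i]}$ is the $i$th row of $Z$.

**Lemma 10.** *Every consistent extension of $\overline{V^0(2)}$ by universal sentences, possibly with finitely many new constants, has a countable recursively saturated model satisfying the choice scheme*
$$\forall i<b\ \exists Y\,\theta(i,Y)\ \to\ \exists Z\ \forall i<b\ \theta(i,Z^{[i]})$$
*for open $\theta$ with parameters.*

*Proof.* Every consistent universal theory has a Herbrand saturated model [A2]. In such a model, every $\exists\forall$ sentence with parameters that is consistent with the universal diagram is true.

If the premise of the scheme holds there, its negation is inconsistent with the universal diagram. By Herbrand's theorem there are finitely many terms $t_j(i)$, with parameters, such that for each $i<b$ one of them is a witness. Comprehension gives a string $Z$ whose $i$th row is the first such witness.

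Finally, pass to a countable recursively saturated model of the same complete theory. ∎

## 4. From Nullstellensatz refutations to certificates

From now on all polynomials are over $\mathbb F_2$. Fix variables $x_1,\dots,x_n$. A *program* $\Pi$ is a list of polynomials
$$v_u+\sum_{0\le w<u}\ell_{uw}(x)\,v_w\qquad(1\le u\le N),$$
where $v_0=1$, the variables $v_1,\dots,v_N$ are new, and the $\ell_{uw}$ are affine forms. We regard these polynomials as equations defining the $v_u$. They describe a parity branching program.

The theory $V^0(2)$ cannot evaluate programs. The next lemma eliminates a program from a refutation without evaluating it.

**Lemma 11.** *For each fixed $d\ge2$, $V^0(2)$ proves the following. Let $Q$ be a list of polynomials in $x$ of degree at most 2, and let $\Pi$ be a program. If*
$$1=\sum_{q\in Q\cup\Pi}g_q\,q\qquad\text{with }\deg g_q\le d-2,\tag{4}$$
*then $Q$ has a certificate.*

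*Proof.* **Setup.** Insert $n$ new variables at the front of the program, with equations $v_i+x_iv_0$, and renumber the old ones. Treat $v_0$ as an indeterminate, put $\ell_{uu}=1$, and write
$$y_u=\sum_{w\le u}\ell_{uw}(x)\,v_w\qquad(u\ge1).$$
In particular, $y_i=v_i+x_iv_0$ for $1\le i\le n$.

In (4), rename each $x_i$ to $v_i$. Use $v_0$ to homogenize each $q$ to degree 2 and each $g_q$ to degree $d-2$. We obtain an identity in the $v$'s alone:
$$v_0^d=\sum_q\hat g_q\,\hat q.\tag{5}$$

Order the monomials of degree $d$ in the $v$'s lexicographically by their decreasingly sorted tuples of indices. Lowering an index makes a monomial smaller, and $v_0^d$ is least. A *line* is a form of degree $d$ in the $v$'s whose coefficients are affine forms in $x$. We identify a line with its row of coefficients.

For a monomial $\nu$ of degree $d-1$ and $u\ge1$, let $L(\nu,u)=\nu y_u$. Its largest monomial is $\nu v_u$, with coefficient 1. Call $L(\nu,u)$ *initial* if no index in $\nu$ exceeds $u$.

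Every monomial other than $v_0^d$ is the largest monomial of exactly one initial line. Let $G$ be the matrix of initial lines, in that order. Then
$$S=\begin{pmatrix}e_1^T\\G\end{pmatrix}\tag{6}$$
is square and lower unitriangular, with affine entries.

**Derived lines.** We now list further lines. Each is a combination, with affine coefficients, of initial lines and earlier derived lines, up to an error term in step 3.

*Step 1: the non-initial $L(\nu,u)$, in nondecreasing order of $\nu v_u$.* Write $\nu=\rho v_w$, where $w>u$ is the largest index in $\nu$. Expanding $\rho y_wy_u$ in two ways gives
$$\sum_{w'\le w}\ell_{ww'}\,L(\rho v_{w'},u)=\sum_{u'\le u}\ell_{uu'}\,L(\rho v_{u'},w).$$
The term $w'=w$ is the line to be derived. The term $u'=u$ is initial. Every other line here has a strictly smaller largest monomial, so it is initial or was derived earlier.

*Step 2: the lines $\rho\hat q$, for $q\in\Pi$ and monomials $\rho$ of degree $d-2$.* Let $q$ be the equation for $v_u$, and let $c_{uwi}$ be the coefficient of $x_i$ in $\ell_{uw}$. Then
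$$\rho\hat q=L(\rho v_0,u)+\sum_{w<u}\sum_{i=1}^nc_{uwi}\,L(\rho v_w,i).$$

*Step 3: the lines $\rho\hat q$, for $q\in Q$.* Put $x_0=1$, $y_0=0$ and $L(\nu,0)=0$. Write $q=\sum_{0\le i\le j\le n}q_{ij}x_ix_j$. Since $v_iv_j=v_jy_i+x_iv_0y_j+x_ix_jv_0^2$, we have
$$\rho\hat q=\sum_{i\le j}q_{ij}\bigl(L(\rho v_j,i)+x_iL(\rho v_0,j)\bigr)+q(x)\,\rho v_0^2.$$
The last term is the error. Its only possibly nonzero coefficient is $q\in Q$.

*Step 4: the line $v_0^d$.* By (5), it is a sum of lines from steps 2 and 3.

**The factorization.** Let $D$ be the matrix of derived lines. The identities above say that
$$TD+CG=E,$$
where $T$ and $C$ have affine entries, $T$ is lower unitriangular, and every entry of $E$ lies in $Q\cup\{0\}$. For $\varepsilon=(0,\dots,0,1)$, step 4 gives $\varepsilon D=e_1^T$. Put
$$A=\begin{pmatrix}T&C\\ \varepsilon&0\\0&I\end{pmatrix},\qquad B=\begin{pmatrix}I&D\\0&G\end{pmatrix}.$$
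Then
$$AB=\begin{pmatrix}T&E\\ \varepsilon&e_1^T\\0&G\end{pmatrix}=\begin{pmatrix}T&E\\ *&S\end{pmatrix}.$$
The rows and columns of $AB$ are indexed by the derived lines followed by the monomials. The inner index set is the same set with $v_0^d$ removed. Since $T$ and $S$ are lower unitriangular, this is a certificate.

**Formalization.** All entries are explicit sums of input bits, and all identities follow by rearranging sums. The index sets need not be counted. Their elements are tuples of fixed length, which we code in an order-preserving way by numbers below some $m$. On the unused numbers we extend $A$ and $B$ by identity blocks. Thus the argument takes place in $V^0(2)$. ∎

## 5. Adjoining linear algebra to a model

**Theorem 12.** *Let $\mathcal M$ be a countable recursively saturated model of $\overline{V^0(2)}$ satisfying the choice scheme. Let $Q\in\mathcal M$ be a list of polynomials of degree at most 2 in $x_1,\dots,x_n$ that contains every $x_i^2+x_i$. Suppose that $Q$ has no certificate in $\mathcal M$. Then one can add strings to $\mathcal M$, without adding numbers, to obtain a model $\mathcal N$ of $V{\oplus}L$ in which $Q$ has a common zero.*

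We adjoin formal solutions to all programs, show that the resulting ring is a nonzero Boolean ring, and map it generically to $\mathbb F_2$. Throughout, "coded" means coded by a string of $\mathcal M$.

### 5.1 The ring

Enumerate the programs of $\mathcal M$ as $\Pi_1,\Pi_2,\dots$, listing each infinitely often and giving them disjoint variables. For standard $k$, let $P_k$ be the set of coded polynomials of degree at most $k$ in $x$ and the variables of $\Pi_1,\dots,\Pi_k$. Then $P=\bigcup_kP_k$ is a commutative ring.

A *family* is a coded array of members of a single $P_k$. Its length may be nonstandard. Families are closed under entrywise sum and product, coded reindexing, coded case distinctions, and summation over an index.

Let $\mathfrak a\subseteq P$ consist of all sums $\sum_qg_q\,q$, where $q$ ranges over $Q\cup\Pi_1\cup\dots\cup\Pi_k$ for some standard $k$, and $(g_q)$ is a family. This is an ideal. The concatenation of $\Pi_1,\dots,\Pi_k$ is a program, so Lemma 11 gives $1\notin\mathfrak a$. Thus
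$$R=P/\mathfrak a$$
is a nonzero ring in which $x$ is a zero of $Q$ and every coded program has a solution.

**Lemma 13.** *If every member of a family $(p_i)_{i<b}$ lies in $\mathfrak a$, then $\sum_ip_i\in\mathfrak a$.*

*Proof.* Let the family lie in $P_k$, and let $\Pi$ be the concatenation of $\Pi_1,\dots,\Pi_k$. Let $\theta_d(i,Y)$ be an open formula saying that $Y$ codes a program $\Pi'$ on new variables and an identity
$$p_i=\sum_{q\in Q\cup\Pi\cup\Pi'}g_q\,q\qquad\text{with }\deg g_q\le d.$$
For each $i<b$, there is a standard $d$ with $\exists Y\,\theta_d(i,Y)$. So the recursive type $\{i<b\}\cup\{\neg\exists Y\,\theta_d(i,Y):d\in\mathbb N\}$ is omitted. By recursive saturation it is not finitely satisfiable. Hence one standard $d$ works for all $i$.

Choice gives a coded sequence of programs $\Pi'_i$ and corresponding identities. Pad the $\Pi'_i$ to a common length and concatenate them on disjoint variables. The result is a coded program, so it occurs as $\Pi_l$ for some $l>k$. Rename the variables accordingly and sum the identities. ∎

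By a family in $R$ we mean the image of a family in $P$. By Lemma 13, its sum depends only on its members as elements of $R$. All vectors and matrices over $R$ below are families. Their products are therefore well defined and associative.

**Lemma 14.**

(a) *Every coded lower unitriangular matrix of affine forms in $x$ is invertible over $R$.*

(b) *Every family in $R$ has the form $a_i=\alpha_iz$, where $(\alpha_i)$ is a coded array of rows over $\mathbb F_2$, and $z=S^{-1}e_1$ for a matrix $S$ as in (a).*

(c) *Every $a\in R$ satisfies $a^2=a$.*

(d) *Every lower unitriangular matrix over $R$ is invertible.*

*Proof.* (a) Let $U$ be the matrix. The equations $UW=I$ form a program in the entries of $W$, ordered by increasing row. The equations $W'U=I$ form a program in the entries of $W'$, ordered by decreasing column. Both have solutions in $R$, and $W'=W'UW=W$.

(b) Let the family come from $P_k$ with $k\ge2$. Apply the setup of Lemma 11 to the concatenation of $\Pi_1,\dots,\Pi_k$, with $d=k$. Let $z$ list the values in $R$ of the monomials of degree $d$, where $v_0=1$ and $v_i=x_i$ for $1\le i\le n$. Every $y_u$ vanishes in $R$, so $Sz=e_1$ for the matrix $S$ in (6). Take $\alpha_i$ to be the coefficient row of the homogenized $a_i$.

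(c) Induction in $\mathcal M$ gives $(\sum_ia_i)^2=\sum_ia_i^2$ for every family. Since $Q$ contains every $x_i^2+x_i$, each affine form in $x$ is idempotent in $R$. Square each equation of $Sz=e_1$. This shows that the entrywise square of $z$ solves the same system, so it equals $z$ by (a). Hence $(\alpha z)^2=\alpha z$ for every coded row $\alpha$ over $\mathbb F_2$. Now apply (b).

(d) We first solve an arbitrary recursion
$$s_0=1,\qquad s_u=\sum_{w<u}a_{uw}s_w\quad(u\geq1),\tag{7}$$
where $(a_{uw})$ is a family in $R$. By (b), write $a_{uw}=\alpha_{uw}z$ with $Sz=e_1$. Introduce vectors of unknowns $t_u$ and the equations
$$St_u=s_ue_1\quad(u\ge0),\qquad s_u=\sum_{w<u}\alpha_{uw}t_w\quad(u\ge1).$$
In the order $t_0,s_1,t_1,s_2,\dots$, these form a program, so they have a solution in $R$. By (a), $t_u=s_uz$. Thus $(s_u)$ solves (7).

For a lower unitriangular $U$ over $R$, both $UW=I$ and $W'U=I$ are recursions of the form (7). Conclude as in (a). ∎

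### 5.2 A generic homomorphism

**Lemma 15.** *There is a ring homomorphism $h:R\to\mathbb F_2$ such that, for every family $(a_i)$,*
$$h\Bigl(\sum_ia_i\Bigr)=1\quad\Longrightarrow\quad h(a_i)=1\text{ for some }i.\tag{8}$$

*Proof.* The ring $R$ is a nonzero Boolean ring, and there are countably many families. We build a descending sequence of nonzero elements, starting from 1 and treating one family at each step.

Let $c$ be the current element, and let $\sigma=\sum_ia_i$. If $c(1+\sigma)\ne0$, take this as the next element. Otherwise $\sum_ica_i=c\sigma=c\ne0$. By Lemma 13, some $ca_i$ is nonzero, and we take that.

Let $h$ be given by an ultrafilter containing the whole sequence. For each family, either $h(\sigma)=0$ or some $h(a_i)=1$. ∎

### 5.3 Proof of Theorem 12

Let $\mathcal N$ have the numbers of $\mathcal M$. Its strings are the sets $\{i<b:h(a_i)=1\}$, for families $(a_i)_{i<b}$. These include all strings of $\mathcal M$.

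Call a bounded relation on numbers *represented* if it is obtained from a family in this way. Represented relations are closed under Boolean operations and coded reindexing.

*Bounded quantifiers.* Given a family $(a_{j,i})$ with $i<b$, Lemma 14(d) supplies a family satisfying
$$p_{j,0}=1,\qquad p_{j,i+1}=p_{j,i}(1+a_{j,i}).$$
Fix $j$ and omit it from the notation. We claim that, for every $c\le b$,
$$h(p_c)=1\iff h(a_i)=0\text{ for all }i<c.\tag{9}$$
Telescoping gives
$$1+p_c=\sum_{i<c}p_ia_i.\tag{10}$$
Together with (8), this proves the implication from right to left.

For the other direction, fix $i<c$ and put $r_k=p_ka_i$ for $i<k\le c$. Then $r_{i+1}=0$ by Lemma 14(c), and $r_{k+1}=(1+a_k)r_k$. This is a homogeneous unitriangular system, so $r_c=0$ by Lemma 14(d). Hence $h(p_c)h(a_i)=0$, which proves (9).

Thus represented relations are closed under bounded quantification.

*The axioms of $V^0$.* If the string represented by $(a_i)_{i<b}$ is nonempty, then $h(p_b)=0$. By (8) and (10), some $i$ has $h(p_ia_i)=1$. By (9), this $i$ is the least element of the string. Reversing the indices gives a greatest element. So $|X|$ is defined for every string, and the basic axioms hold.

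In a $\Sigma_0^B$ formula, the lengths of the string parameters are numbers of $\mathcal M$. Its number terms therefore define coded maps on every bounded domain. Induction on the formula shows that it defines a represented relation there. This is $\Sigma^B_0$ comprehension.

*Parity.* The partial sums of a family form a family, and their images under $h$ satisfy the recurrence for prefix parities. So $\mathcal N\models V^0(2)$. Moreover, the sum of the bits $h(a_i)$, computed in $\mathcal N$, is $h(\sum_ia_i)$. In particular, $h$ takes matrix products over $R$ to matrix products in $\mathcal N$.

*Powering.* Every square matrix in $\mathcal N$ is $h(A)$ for some matrix $A$ over $R$. The equations $W_0=I$ and $W_{j+1}=AW_j$ for $j<k$ form a unitriangular system. It has a solution by Lemma 14(d), and the image of this solution is the required sequence of powers. Hence $\mathcal N\models V{\oplus}L$.

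Finally, every member of $Q$ vanishes at $x$ in $R$. Since $h$ preserves sums of families, the string $(h(x_i))_{i\le n}$ is a common zero of $Q$ in $\mathcal N$. ∎

Since $\mathcal M$ and $\mathcal N$ have the same numbers, $\Sigma^B_0$ formulas with parameters from $\mathcal M$ have the same truth value in both.

## 6. Proofs of the remaining results

**Proof of Theorem 2.** One inclusion is Corollary 9. For the other, suppose that $V{\oplus}L$ proves the universal closure of a $\Sigma^B_0$ formula $\varphi$ and that $V^0(2)+\mathrm{SO}$ does not.

Apply Lemma 10 to $\overline{V^0(2)}+\mathrm{SO}+\neg\varphi(\bar c)$, with new constants $\bar c$, to obtain a model $\mathcal M$. Take $n=0$ and $Q=\emptyset$. A certificate for $Q$ is a counterexample to SO, so $\mathcal M$ contains none. Theorem 12 gives a model of $V{\oplus}L+\neg\varphi(\bar c)$, a contradiction. ∎

**Proof of Theorem 3.** For soundness, argue in $V^0(2)$. Given an assignment satisfying $F$, set $w_{C,l}=1$ exactly when $l$ is the first true literal of $C$. This gives a common zero of $Q_F$. Evaluating a certificate at this point gives a counterexample to SO, since evaluation commutes with the matrix product by rearranging sums. By Corollary 9, certificates are $V{\oplus}L$-sound.

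Now let Ref define a $V{\oplus}L$-sound system. With new constants $F,\pi,W$, consider the universal theory
$$\overline{V^0(2)}+\mathrm{Ref}(F,\pi,W)+\text{“}Q_F\text{ has no certificate”}.$$
If it were consistent, Lemma 10 and Theorem 12 would give a model of $V{\oplus}L+\mathrm{Ref}(F,\pi,W)$ in which $Q_F$ has a common zero. At that point $\sum_{l\in C}w_{C,l}\,l=1$ for every clause $C$, so every clause has a true literal. This contradicts the provable soundness of the system.

Hence $\overline{V^0(2)}$ proves that $\mathrm{Ref}(F,\pi,W)$ implies the existence of a certificate for $F$. By Herbrand's theorem, one of finitely many fixed terms in $F,\pi,W$ is such a certificate. Given $F$ and $\pi$, we compute $W$, evaluate these terms and test the results, all in polynomial time. ∎

**Proof of Corollary 4.** Take a certificate of order $m$ for $F$. Replace $w_{C,l}$ by the formula "$l$ is the first true literal of $C$". Substitute for each variable of $O_m$ the corresponding entry or partial sum from the certificate, written as a parity of conjunctions.

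The substituted clauses of $O_m$ have polynomial-size, constant-depth derivations from $F$ using parity gates. One derives the equations $Q_F$, multiplies out products of two affine forms, and collects coefficients. So an $\mathcal R$-refutation of $O_m$ yields one of $F$, with polynomial overhead and a constant increase in depth.

(a) This substitution and Theorem 3 give the forward direction. Conversely, the system in which $1^m$ refutes $O_m$ is $V{\oplus}L$-sound by Corollary 9. Simulating it gives short refutations of $O_m$.

(b) The first bound follows from Theorem 3. For the second, [HT] gives Frege proofs of size $m^{O(\log m)}$ that the determinant over $\mathbb F_2$ is multiplicative and equals the product of the diagonal on triangular matrices. These refute $O_m$ as in Corollary 9: the padded $B$ equals $\operatorname{diag}(0,1,\dots,1)B$ and so has determinant 0. Now apply the substitution above. ∎

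## 7. What remains open

We prove no Frege lower bound. By Corollary 4, a superpolynomial lower bound on the order of certificates would give one.

Our reversal uses the freedom to have arbitrary entries below the diagonal. We do not know whether the ordinary Oddtown theorem, or $AB=I\to BA=I$, can replace SO. Ken [Ke] conjectures that over $V^0$ ordinary Oddtown does not even imply counting modulo 3. We also do not know an analogue of Theorem 2 for $V\#L$.
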